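\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathbf 1}

\begin{document}

\title[Small cap decoupling in all dimensions]{Small cap decoupling for the paraboloid\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the small cap decoupling conjecture of Demeter, Guth and Wang for the paraboloid in $\R^n$, for every $n$ and for cubical caps of every size. We deduce it from the recent restriction theorem for the paraboloid, through a refined local smoothing inequality for sparse data. This gives sharp moment estimates for quadratic exponential sums over short time intervals.
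\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $n=d+1\ge2$. For a dyadic number $K\ge1$, let $\cP_K$ be the partition of $[0,1]^d$ into cubes of side $1/K$. For $\tau\subset\R^d$, the $\delta$-neighborhood of the part of the paraboloid above $\tau$ is
$$\cN_\delta(\tau)=\{(\xi,\zeta)\in\R^d\times\R:\ \xi\in\tau,\ |\zeta-|\xi|^2|\le\delta\}.$$
Demeter, Guth and Wang \cite{DGW} proposed the following family of inequalities.

\begin{conjecture}\label{conj}
Let $\frac12\le\alpha\le1$ and let $N=R^\alpha$ be dyadic. For $\gamma\in\cP_N$, let $F_\gamma$ be Fourier supported in $\cN_{1/R}(\gamma)$. Then for $2\le p\le p_\alpha:=2+\frac2{\alpha d}$ and all $\e>0$,
\begin{equation}\label{conj-eq}
\Big\|\sum_\gamma F_\gamma\Big\|_{L^p(\R^n)}\lesssim_\e R^\e N^{d(\frac12-\frac1p)}\Big(\sum_\gamma\|F_\gamma\|_{L^p(\R^n)}^p\Big)^{1/p}.
\end{equation}
\end{conjecture}

This family joins decoupling ($\alpha=\frac12$) to restriction ($\alpha=1$). The critical exponents at its two ends will be denoted throughout by
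$$q=2+\frac2d=\frac{2n}{n-1},\qquad q_*=2+\frac4d=\frac{2(n+1)}{n-1}.$$
The case $\alpha=\frac12$ follows from the theorem of Bourgain and Demeter, which we state for boundedly overlapping caps.

\begin{theorem}[\cite{BD}]\label{BD-thm}
Let $2\le p\le q_*$ and $A\ge1$. If $F_\tau$ is Fourier supported in $\cN_{A/K^2}(A\tau)$ for each $\tau\in\cP_K$, then
$$\Big\|\sum_\tau F_\tau\Big\|_p\lesssim_{A,\e}K^\e\Big(\sum_\tau\|F_\tau\|_p^2\Big)^{1/2}.$$
\end{theorem}

The case $\alpha=1$ is equivalent to Stein's restriction conjecture for the operator
$$Ef(x,t)=\int_{\R^d}e(x\cdot\xi+t|\xi|^2)f(\xi)\,d\xi,\qquad e(s)=e^{2\pi is}.$$
That conjecture was recently settled in manuscripts of OpenAI, first for $n=3$ \cite{OAI3}, and then for all $n$ as a consequence of local smoothing for the wave equation \cite{OAI}. See \cite[Section 1.1]{Wa1} for the statement in the form below, and \cite{Wa2} for an exposition of \cite{OAI}.

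\begin{theorem}[\cite{OAI}]\label{R-thm}
If $p>q$ and $f$ is supported in the unit ball, then $\|Ef\|_{L^p(\R^n)}\lesssim_p\|f\|_p$.
\end{theorem}

The intermediate cases do not follow by interpolation, since each $\alpha$ comes with its own partition. Composing the two theorems is not enough either. If one decouples into caps of side $N/R$ and then applies the restriction estimate on each cap, the $p$-th power of \eqref{conj-eq} is missed by the factor $R^{(2\alpha-1)(1-\alpha)/\alpha}$ at $p=p_\alpha$.

For $n=2$, Conjecture \ref{conj} was proved in \cite{DGW} and sharpened in \cite{FGM}. For $n\ge3$, Guth, Maldague and Oh \cite{GMO} obtained small cap estimates in a restricted range of $p$. We are not aware of an earlier proof for all $\alpha$ in any dimension $n\ge3$.

\smallskip

In this paper we prove Conjecture \ref{conj} for all $n$ and $\alpha$. Wang and Wu \cite{WW}, and Demeter and Wu \cite{DW} for the hyperbolic paraboloid, derived restriction estimates from two ingredients: a decoupling inequality that detects how many tubes pass through a point, and an incidence bound for that number. We combine the same kinds of ingredients, but we use restriction as an input and obtain decoupling as the output.

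\subsection{Refined local smoothing}
Write $U_tg=E\widehat g(\cdot,t)$ for the Schr\"odinger propagator. Fix $\varphi\in C_c^\infty(\R^d)$. For $\tau\in\cP_K$ with center $c_\tau$, let $\Pi_\tau$ be the Fourier multiplier on $\R^d$ with symbol $\varphi(K(\xi-c_\tau))$.

\begin{definition}
Let $r\le\rho$ be dyadic. A function on $\R^d$ is {\bf $(r,\rho,M)$-sparse} if it vanishes outside a union of dyadic $r$-cubes, at most $M$ of which lie in any one dyadic $\rho$-cube.
\end{definition}

Our main tool is the following inequality.

\begin{theorem}[Refined local smoothing]\label{sparse-thm}
Let $k\ge2$ and $\rho\ge k^3$ be dyadic, and let $M\ge1$. Assume that $h_\tau\in L^q(\R^d)$ is $(\rho/k,\rho,M)$-sparse for each $\tau\in\cP_k$. Then
\begin{equation}\label{sparse-eq}
\frac1\rho\int_{-\rho}^{\rho}\Big\|\sum_\tau U_t\Pi_\tau h_\tau\Big\|_q^q\,dt\lesssim_\e\rho^\e M^{1/d}\sum_\tau\|h_\tau\|_q^q.
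\end{equation}
\end{theorem}

The wave $U_t\Pi_\tau h_\tau$ travels along tubes of radius $\rho/k$ and length $\rho$. By the Kakeya estimate, a typical point of such a tube lies in no more than about $M$ tubes. On the set of these points, \eqref{sparse-eq} follows from Theorem \ref{BD-thm}. However, the tubes are much thicker than wave packets, and the waves inside them may focus exactly where the overlap is large. We avoid that region by observing each tube only at times when it meets few others. Local smoothing then recovers the whole solution from these observations.

\subsection{Small cap decoupling}
Here is our main result.

\begin{theorem}\label{main-thm}
Conjecture \ref{conj} is true for every $n\ge2$ and every $\frac12\le\alpha\le1$. More generally, under the same hypotheses, for all $2\le p<\infty$,
\begin{equation}\label{main-eq}
\Big\|\sum_\gamma F_\gamma\Big\|_p^p\lesssim_\e R^\e\big(N^{d(\frac p2-1)}+R^{-1}N^{d(p-2)}\big)\sum_\gamma\|F_\gamma\|_p^p.
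\end{equation}
\end{theorem}

\begin{corollary}\label{exp-cor}
Let $0\le\sigma\le1$ and $2\le p<\infty$. For every integer $N\ge1$, every interval $I$ of length $N^{-\sigma}$ and all complex numbers $a_m$,
\begin{multline*}
\frac1{|I|}\int_I\int_{[0,1]^d}\Big|\sum_{m\in\{1,\dots,N\}^d}a_m e(m\cdot x+|m|^2t)\Big|^p dx\,dt\\
\lesssim_\e N^\e\big(N^{d(\frac p2-1)}+N^{d(p-2)-2+\sigma}\big)\sum_m|a_m|^p.
\end{multline*}
\end{corollary}

Both estimates are sharp up to the $\e$-loss. Random signs $a_m=\pm1$ account for the first term. The choice $a_m=1$, $I=[0,N^{-\sigma}]$ accounts for the second.

The proof of Theorem \ref{main-thm} is an induction on two scales: the side $1/K$ of the caps, and a spatial scale $r$ at which we control the local $L^2$ mass of each cap. It starts at $(K,r)=(R/N,N)$. At each step we sort the cubes of side $r/k$ into light and heavy ones, where $k$ is a small power of $R$. On the light part we control the mass at the finer scale, so we pass to $(K,r/k)$. The heavy part is sparse, so Theorem \ref{sparse-thm} lets us merge caps with a gain and pass to $(K/k,r)$. The process stops when $K$ is close to $1$, where local smoothing applies, or when $r$ is close to $K$, where decoupling applies. The outcome is a splitting of the solution into an $L^q$ part and an $L^{q_*}$ part. The separation of heavy cubes is modeled on the pruning of wave packets in \cite{GMW} and \cite{FGM}. Here the pruned part is not an error term, and it is the source of the gain.

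\begin{remark}\rm
We use Theorem \ref{R-thm} as a black box, and only in the given dimension. Thus, independently of \cite{OAI3,OAI}, our argument shows that in each dimension Conjecture \ref{conj} is equivalent to the restriction conjecture for the paraboloid.
\end{remark}

\begin{remark}\rm
The conjecture also has a version for boxes with unequal sides $R^{-\alpha_1},\dots,R^{-\alpha_d}$, see \cite{DGW,GMO}. We do not prove that version. Nor do we treat hyperbolic paraboloids. For them Theorem \ref{BD-thm} fails, and we do not know whether the bilinear substitute from \cite{DW} can take its place.
\end{remark}

\noindent{\bf Notation:}
We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on $d,p,\alpha,\varphi$ and other fixed parameters, but not on the scales or on the functions being estimated. We write $X\lessapprox Y$ if $X\lesssim_\e R^\e Y$ for all $\e>0$. An $r$-cube is an axis-parallel cube of side $r$. For a cube $\tau$, $c_\tau$ is its center and $A\tau$ is its concentric dilate. For a function $u$ on $\R^d\times\R$ we write $u(t)=u(\cdot,t)$.

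\section{Consequences of the restriction theorem}

The material in this section is standard. We include short proofs in order to fix the formulations that we need.

\subsection{Kernels, rescaling and local mass}
Let $\tau\in\cP_K$, and let $G_{\tau,t}$ be the convolution kernel of $U_t\Pi_\tau$. Then $|G_{\tau,t}|\lesssim K^{-d}$. The substitution $\xi=c_\tau+\eta/K$ and integration by parts give, for every $m$,
$$|G_{\tau,t}(x)|\lesssim_m K^{-d}\big(|x+2tc_\tau|/K\big)^{-m}\quad\text{if }|x+2tc_\tau|\ge C(K+|t|/K).$$
Consequently,
\begin{equation}\label{L1}
\|G_{\tau,t}\|_1\lesssim(1+|t|/K^2)^d,
\end{equation}
\begin{equation}\label{tail}
\int_{|x+2tc_\tau|\ge D}|G_{\tau,t}(x)|\,dx\lesssim_m(D/K)^{-m}\quad\text{if }D\ge C(K+|t|/K).
\end{equation}

Next, let $L\le K$ and $\omega=a+L^{-1}[0,1]^d\in\cP_L$. For $\tau\in\cP_K$ inside $\omega$, put $\tilde\tau=L(\tau-a)\in\cP_{K/L}$ and $\tilde h_{\tau}(x)=e(-La\cdot x)h_\tau(Lx)$. A change of variables gives the parabolic rescaling identity
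\begin{equation}\label{rescale}
\Big\|\sum_{\tau\subset\omega}U_{L^2t}\Pi_\tau h_\tau\Big\|_q^q=L^d\Big\|\sum_{\tau\subset\omega}U_t\Pi_{\tilde\tau}\tilde h_\tau\Big\|_q^q,\qquad\|h_\tau\|_q^q=L^d\|\tilde h_\tau\|_q^q.
\end{equation}

We measure local mass with the translation invariant norm
$$\|g\|_{(r)}=\sup_{Q:\;r\text{-cube}}\Big(\frac1{|Q|}\int_Q|g|^2\Big)^{1/2}.$$

\begin{lemma}\label{mass-lem}
Let $r\ge K$, and let $\tau$ range over $\cP_K$.
\begin{enumerate}
\item If $|t|\le Kr$, then $\|U_t\Pi_\tau h\|_{(r)}\lesssim\|h\|_{(r)}$.
\item If each $g_\tau$ is Fourier supported in $A\tau$, then $\|\sum_\tau g_\tau\|_{(r)}^2\lesssim_A\sum_\tau\|g_\tau\|_{(r)}^2$.
\item $\|\Pi_\tau h\|_\infty\lesssim(r/K)^{d/2}\|h\|_{(r)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an $r$-cube $Q$. For (1), note that $K+|t|/K\le2r$. The part of $h$ supported in $CQ+2tc_\tau$ is handled by Plancherel's theorem. By \eqref{tail}, the contribution of the rest is dominated on $Q$ by the convolution of $|h|$ with a function of $L^1$ norm $O(1)$.

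For (2), take a Schwartz function $\psi_Q$ adapted to $Q$, with $|\psi_Q|\ge1$ on $Q$ and Fourier support in $B(0,1/r)$. The functions $\psi_Qg_\tau$ have boundedly overlapping Fourier supports, and $\|\psi_Qg_\tau\|_2^2\lesssim|Q|\|g_\tau\|_{(r)}^2$.

For (3), the decay of $G_{\tau,0}$ gives $\|\Pi_\tau h\|_\infty\lesssim\|h\|_{(K)}\le(r/K)^{d/2}\|h\|_{(r)}$.
\end{proof}

\subsection{Local smoothing and Kakeya}
Part (1) of the next proposition is the case $\alpha=1$ of Conjecture \ref{conj}, written for solutions. The deduction of (2) from restriction is due to Rogers \cite{Ro}, and uses the change of variables from \cite{Ca}. That of (3) is classical, see \cite{Bo}.

\begin{proposition}\label{cons-prop}
Let $\rho,k\ge1$ be dyadic.
\begin{enumerate}
\item For all $h_\gamma\in L^q(\R^d)$,
\begin{equation}\label{alpha1}
\frac1\rho\int_{-\rho}^\rho\Big\|\sum_{\gamma\in\cP_\rho}U_t\Pi_\gamma h_\gamma\Big\|_q^q\,dt\lesssim_\e\rho^{1+\e}\sum_\gamma\|h_\gamma\|_q^q.
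\end{equation}
\item If $g$ is Fourier supported in $[-A,A]^d$, then
\begin{equation}\label{LS}
\frac1\rho\int_\R\frac{\|U_tg\|_q^q}{(1+|t|/\rho)^2}\,dt\lesssim_{A,\e}\rho^\e\|g\|_q^q.
\end{equation}
\item Let $r>0$, and let $\T$ be a finite family of tubes of the form
$$T=\{(x,t):\ 0\le t\le kr,\ |x+2tc_\tau-y_T|\le Ar\},\qquad\tau\in\cP_k,$$
with at most $M$ tubes for each $\tau$. Then
\begin{equation}\label{kakeya}
\int\Big(\sum_{T\in\T}\Id_T\Big)^{1+1/d}\lesssim_{A,\e}k^\e M^{1/d}\sum_{T\in\T}|T|.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Interpolate Theorem \ref{R-thm}, for $p$ close to $q$, with the identity $\|Ef(\cdot,t)\|_2=\|f\|_2$. For $f$ supported in $[0,1]^d$ this gives
\begin{equation}\label{localR}
\int_{-\rho}^\rho\int_{\R^d}|Ef|^q\lesssim_\e\rho^\e\|f\|_q^q.
\end{equation}

(1) By \eqref{tail}, truncating the kernels to $|x|\le C\rho^{1+\e}$ changes the operator by one of norm $O_\e(1)$. The truncated operator sends data in different dyadic $\rho$-cubes to functions whose supports have overlap $O(\rho^{d\e})$. At the cost of $\rho^{O(\e)}$, we may therefore assume that all $h_\gamma$ are supported in $[0,\rho]^d$. Let $f$ be the Fourier transform of $\sum_\gamma\Pi_\gamma h_\gamma$. Then
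$$\|f\|_q^q\lesssim\rho^{-d}\sum_\gamma\|h_\gamma\|_1^q\le\rho^{d(q-2)}\sum_\gamma\|h_\gamma\|_q^q=\rho^2\sum_\gamma\|h_\gamma\|_q^q.$$
The support of $f$ is covered by $O(1)$ unit cubes, and \eqref{localR} applies to each of them by Galilean invariance.

(2) Write $g=\Pi g$, where $\Pi=\Pi_{[0,1]^d}$ for a suitable $\varphi$. The range $|t|\le1$ is covered by \eqref{L1}. By dyadic summation, it suffices to prove
$$\int_{\rho/2\le|t|\le\rho}\|U_t\Pi h\|_q^q\,dt\lesssim_\e\rho^{1+\e}\|h\|_q^q$$
for all dyadic $\rho\ge1$. As in (1), we may assume that $h$ is supported in $[0,\rho]^d$. We may then discard $\Pi$, which is bounded on $L^q$. With $f(\xi)=h(\rho\xi)$, the explicit kernel of $U_t$ gives
$$|U_th(x)|=|2t|^{-d/2}\rho^d\,\Big|Ef\Big(\frac{\rho x}{2t},-\frac{\rho^2}{4t}\Big)\Big|.$$
The change of variables has Jacobian $\sim1$ when $|t|\sim\rho$. So \eqref{localR} bounds the integral by $C_\e\rho^{dq/2+\e}\|f\|_q^q=C_\e\rho^{1+\e}\|h\|_q^q$.

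(3) Splitting $\T$ into $M$ subfamilies and using H\"older's inequality, we reduce to $M=1$. By dilation, we may take $r=ck$ with $c$ small in terms of $A$ and $d$. For the tube $T$ associated with $\tau$, let $f_T(\xi)=e(-y_T\cdot\xi)\Id_\tau(\xi)$. Then $|Ef_T|\gtrsim k^{-d}$ on $T$. Applying \eqref{localR} to $\sum_T\pm f_T$ and using Khintchine's inequality, we find
$$\int\Big(\sum_T\Id_T\Big)^{q/2}\lesssim_\e k^{dq-d+\e}\,\#\T=k^{d+2+\e}\,\#\T\sim k^\e\sum_T|T|.\qedhere$$
\end{proof}

\section{Refined local smoothing}

In this section we prove Theorem \ref{sparse-thm}. Put $r=\rho/k$, so that $r\ge k^2$. By a limiting argument we may assume that the functions $h_\tau$ have compact support.

Let $\T$ be the finite set of pairs $T=(\tau,b)$, where $\tau\in\cP_k$ and $b$ is a dyadic $r$-cube on which $h_\tau$ is not zero almost everywhere. We refer to these pairs as tubes. For $0\le i<k$, let $I_i=[ir,(i+1)r]$, and let $b_i(T)$ be the dyadic $r$-cube containing $c_b-2irc_\tau$. This cube records the position of $T$ during $I_i$.

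We first choose the times at which each tube will be observed.

\begin{lemma}\label{times-lem}
For every $\e>0$ there are sets $S(T)\subset\{0,\dots,k-1\}$ with $\#S(T)\ge k/2$, such that for each $i$ and each dyadic $r$-cube $b'$,
\begin{equation}\label{times-eq}
\#\{T\in\T:\ i\in S(T),\ b_i(T)=b'\}\lesssim_\e k^\e M.
\end{equation}
\end{lemma}

\begin{proof}
If $T=(\tau,b)$ and $b_i(T)=b'$, then $b$ lies within distance $O(\rho)$ of $b'$. We may thus treat the tubes starting in each dyadic $\rho$-cube separately. So assume that all the cubes $b$ lie in one such cube. Then $\#\T\le k^{2d}$, and there are at most $M$ tubes for each $\tau$.

Given a nonempty $\T'\subset\T$ and $T\in\T'$, let
$$m_i(T)=\#\{T'\in\T':\ b_i(T')=b_i(T)\}.$$
For $T=(\tau,b)$, the cubes $b_i(T)\times I_i$ are contained in a tube as in Proposition \ref{cons-prop}(3), with $y_T=c_b$ and $A=O(1)$. Therefore \eqref{kakeya} gives
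$$\sum_{T\in\T'}\sum_{i=0}^{k-1}m_i(T)^{1/d}\le C_\e k^\e M^{1/d}\,k\,\#\T'.$$
Let $\mu=(4C_\e k^\e)^dM$. At most $\frac14k\,\#\T'$ pairs $(T,i)$ satisfy $m_i(T)>\mu$. So for at least half of the tubes $T\in\T'$, the set $\{i:m_i(T)\le\mu\}$ has at least $k/2$ elements. For these tubes we take $S(T)$ to be this set. Together they contribute at most $\mu$ to the left side of \eqref{times-eq}.

We start with $\T'=\T$, remove the tubes for which $S(T)$ has been defined, and repeat. After $O(\log k)$ rounds no tubes remain. The left side of \eqref{times-eq} is then $O(\mu\log k)$, which suffices since $\e$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse-thm}]
For $T=(\tau,b)$, let $u_T(t)=U_t\Pi_\tau(\Id_bh_\tau)$. We need to estimate $u=\sum_Tu_T$.

\medskip
\noindent{\bf Step 1: Reduction to the selected times.}
Let $a_{T,i}=k/\#S(T)$ if $i\in S(T)$, and $a_{T,i}=0$ otherwise. Then $0\le a_{T,i}\le2$, and
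$$u=\frac1k\sum_{i=0}^{k-1}u^i,\qquad\text{where }u^i=\sum_Ta_{T,i}u_T.$$
Each $u^i$ is a solution, that is, $u^i(t)=U_{t-s}u^i(s)$, and its spatial frequencies are $O(1)$. We apply \eqref{LS} with $g=u^i(s)$ and average over $s\in I_i$. Since $kr=\rho$, we obtain
\begin{equation}\label{step1}
\int_{-\rho}^\rho\|u(t)\|_q^q\,dt\le\frac1k\sum_i\int_{-\rho}^\rho\|u^i(t)\|_q^q\,dt\lesssim_\e\rho^\e\sum_i\int_{I_i}\|u^i(s)\|_q^q\,ds.
\end{equation}

\medskip
\noindent{\bf Step 2: Distant tubes.}
Partition $\R^d\times[0,\rho]$ into the $r$-cubes $\Delta=b'\times I_i$. Let $\T_\Delta$ consist of the tubes $T$ with $i\in S(T)$ and $\operatorname{dist}(b_i(T),b')\le2D$, where $D=C\rho^\e r$ and $C$ is large. By Lemma \ref{times-lem},
\begin{equation}\label{count}
\#\T_\Delta\lesssim_\e\rho^{O(\e)}M.
\end{equation}
Moreover, $\T_\Delta$ contains $O(\rho^{d\e})$ tubes for each $\tau$.

Suppose that $T=(\tau,b)\notin\T_\Delta$ and $i\in S(T)$. Then $|x-y+2tc_\tau|\ge D$ for all $(x,t)\in\Delta$ and $y\in b$. Thus, on $\Delta$,
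$$\Big|u^i-\sum_{T\in\T_\Delta}a_{T,i}u_T\Big|\le Z(x,t):=2\sum_\tau\int_{|z+2tc_\tau|\ge D}|G_{\tau,t}(z)|\,|h_\tau(x-z)|\,dz.$$
We have $k+|t|/k\le2r$ and $D/k\ge\rho^\e$. So \eqref{tail}, with $m$ large in terms of $\e$, gives $\|Z(t)\|_q^q\lesssim_\e\sum_\tau\|h_\tau\|_q^q$ for $0\le t\le\rho$. The contribution of $Z$ to \eqref{step1} is acceptable.

\medskip
\noindent{\bf Step 3: Decoupling.}
Let $\psi_\Delta$ be a Schwartz function adapted to $\Delta$, with $|\psi_\Delta|\ge1$ on $\Delta$ and Fourier support in $B(0,1/r)$. Since $r\ge k^2$, the function $\psi_\Delta u_T$ with $T=(\tau,b)$ is Fourier supported in $\cN_{A/k^2}(A\tau)$ for some $A=O(1)$. We group the tubes of $\T_\Delta$ according to $\tau$ and apply Theorem \ref{BD-thm}. Since $\frac q2-1=\frac1d$, H\"older's inequality and \eqref{count} give
\begin{align*}
\int_\Delta\Big|\sum_{T\in\T_\Delta}a_{T,i}u_T\Big|^q&\lesssim_\e\rho^{O(\e)}\Big(\sum_{T\in\T_\Delta}\|\psi_\Delta u_T\|_q^2\Big)^{q/2}\\
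&\lesssim_\e\rho^{O(\e)}M^{1/d}\sum_{T\in\T}\|\psi_\Delta u_T\|_q^q.
\end{align*}
Finally, $\sum_\Delta|\psi_\Delta(x,t)|^q\lesssim(1+|t|/\rho)^{-2}$. A second application of \eqref{LS}, this time to each $u_T$, shows that
$$\sum_\Delta\sum_{T\in\T}\|\psi_\Delta u_T\|_q^q\lesssim_\e\rho^{1+\e}\sum_{(\tau,b)\in\T}\|\Id_bh_\tau\|_q^q=\rho^{1+\e}\sum_\tau\|h_\tau\|_q^q.$$
Inserting these bounds in \eqref{step1} proves \eqref{sparse-eq}.
\end{proof}

\section{Small cap decoupling}

\subsection{The two-scale induction}
Throughout this subsection we fix a small $\kappa>0$, and let $k$ be the dyadic number in $(R^\kappa,2R^\kappa]$. Implicit constants may depend on $\kappa$.

\begin{proposition}\label{split-prop}
Let $1\le K\le r$ be dyadic with $Kr\le2R$. For $\tau\in\cP_K$, let $g_\tau$ be Fourier supported in $A\tau$, and assume that
\begin{equation}\label{hyp}
K^d\max_\tau\|g_\tau\|_{(r)}^2\le B,\qquad K\sum_\tau\|g_\tau\|_q^q\le\cE.
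\end{equation}
Let $J$ be an interval of length $Kr$, let $s\in J$, and put $u(t)=\sum_\tau U_{t-s}g_\tau$. Then for each $\beta\in[0,1]$ there is a decomposition $u=v+w$ on $\R^d\times J$ such that
\begin{align}
\frac1{|J|}\int_{\R^d\times J}|v|^q&\lessapprox k^{d+6}K^{-\beta}\,\cE,\label{v-bound}\\
\frac1{|J|}\int_{\R^d\times J}|w|^{q_*}&\lessapprox k^{d+6}(r/K)^\beta B^{1/d}\,\cE.\label{w-bound}
\end{align}
The implicit constants may depend on $A$, but not on $\beta$.
\end{proposition}

\begin{proof}
We argue for all $A$ at once, by induction on the least integer $j\ge0$ such that $Kr\le k^j$. Since $j=O(1/\kappa)$, we may lose a factor $\lessapprox1$ and enlarge $A$ at each step. The factor $k^{d+6}$ will arise only in the first two cases below, which do not use the induction hypothesis. The case $j=0$ is included in Case 1.

Write $u_\tau(t)=U_{t-s}g_\tau$, and choose $\varphi$ so that the symbol of $\Pi_\tau$ equals $1$ near $A\tau$.

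\medskip
\noindent{\bf Case 1: $K<k$.}
Take $v=u$ and $w=0$. By H\"older's inequality,
$$\|u(s)\|_q^q\le K^{d(q-1)}\sum_\tau\|g_\tau\|_q^q\le K^{d+1}\cE\le k^{d+2}K^{-\beta}\cE.$$
So \eqref{v-bound} follows from \eqref{LS}.

\medskip
\noindent{\bf Case 2: $r<k^2K$.}
Take $v=0$ and $w=u$. Now $K^2\le|J|\le k^2K^2$. By \eqref{L1}, Lemma \ref{mass-lem}(3) and \eqref{hyp},
$$\|u_\tau(t)\|_\infty^{2/d}\lesssim\Big(1+\frac{|t-s|}{K^2}\Big)^2\|g_\tau\|_\infty^{2/d}\lesssim k^6\Big(1+\frac{|t-s|}{|J|}\Big)^2\frac{B^{1/d}}K.$$
Let $\psi(t)$ be a Schwartz function adapted to $J$, with $|\psi|\ge1$ on $J$ and Fourier support in $[-1/|J|,1/|J|]$. Theorem \ref{BD-thm} applies to the $K^d$ functions $\psi u_\tau$. Since $\frac{q_*}2-1=\frac2d$ and $q_*=q+\frac2d$, we get
\begin{align*}
\int_{\R^d\times J}|u|^{q_*}&\lessapprox K^2\sum_\tau\int_\R|\psi(t)|^{q_*}\|u_\tau(t)\|_\infty^{2/d}\|u_\tau(t)\|_q^q\,dt\\
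&\lesssim k^6B^{1/d}K\sum_\tau\int_\R\frac{\|u_\tau(t)\|_q^q}{(1+|t-s|/|J|)^2}\,dt.
\end{align*}
By \eqref{LS} this is $\lessapprox k^6B^{1/d}|J|\cE$, which gives \eqref{w-bound}.

\medskip
\noindent{\bf Case 3: $K\ge k$ and $r\ge k^2K$.}
Partition $J$ into $k$ intervals $I$ of length $Kr/k$. In each $I$, choose a time $s_I$ at which $\sum_\tau\|u_\tau(t)\|_q^q$ does not exceed its average over $I$. Put $\cE_I=K\sum_\tau\|u_\tau(s_I)\|_q^q$. By \eqref{LS},
\begin{equation}\label{sumI}
\sum_I|I|\,\cE_I\lessapprox|J|\,\cE.
\end{equation}
It therefore suffices to prove \eqref{v-bound} and \eqref{w-bound} on each $\R^d\times I$, with $I$ and $\cE_I$ in place of $J$ and $\cE$. We fix $I$.

\medskip
\noindent{\bf Step 1: Pruning.}
Lemma \ref{mass-lem}(1) gives
\begin{equation}\label{massI}
\|u_\tau(s_I)\|_{(r)}^2\lesssim BK^{-d}.
\end{equation}
Call a dyadic $r/k$-cube $b$ heavy for $\tau$ if
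$$\frac1{|b|}\int_b|u_\tau(s_I)|^2>k^{d\beta}BK^{-d}.$$
Let $h_\tau$ be the restriction of $u_\tau(s_I)$ to the union of these cubes, and let $\ell_\tau=u_\tau(s_I)-h_\tau$. Then $\|\ell_\tau\|_{(r/k)}^2\lesssim k^{d\beta}BK^{-d}$. By \eqref{massI}, the function $h_\tau$ is $(r/k,r,M)$-sparse with $M\sim k^{d(1-\beta)}$. Since $\Pi_\tau u_\tau(s_I)=u_\tau(s_I)$, we have $u=u^{\rm light}+u^{\rm heavy}$, where
$$u^{\rm light}(t)=\sum_\tau U_{t-s_I}\Pi_\tau\ell_\tau,\qquad u^{\rm heavy}(t)=\sum_\tau U_{t-s_I}\Pi_\tau h_\tau.$$

\medskip
\noindent{\bf Step 2: The light part.}
We have $\|\Pi_\tau\ell_\tau\|_q\lesssim\|u_\tau(s_I)\|_q$. Since $r/k\ge K$, Lemma \ref{mass-lem}(1) with $t=0$ gives $\|\Pi_\tau\ell_\tau\|_{(r/k)}^2\lesssim k^{d\beta}BK^{-d}$. So the induction hypothesis applies to $u^{\rm light}$ on $I$, with parameters
\begin{equation}\label{light}
K'=K,\qquad r'=r/k,\qquad B'\sim k^{d\beta}B,\qquad\cE'\sim\cE_I.
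\end{equation}

\medskip
\noindent{\bf Step 3: The heavy part.}
Let $L=K/k$. For $\omega\in\cP_L$, put
$$u^{\rm heavy}_\omega(t)=\sum_{\tau\subset\omega}U_{t-s_I}\Pi_\tau h_\tau.$$
We rescale $\omega$ as in \eqref{rescale}. The functions $\tilde h_\tau$ are $(\rho/k,\rho,M)$-sparse with $\rho=r/L\ge k^3$, and $L^2\rho=|I|$. Theorem \ref{sparse-thm}, summed over $\omega$, gives
$$\frac1{|I|}\int_IL\sum_\omega\|u^{\rm heavy}_\omega(t)\|_q^q\,dt\lessapprox LM^{1/d}\sum_\tau\|h_\tau\|_q^q\lesssim k^{-\beta}\cE_I.$$
Hence there is $s'\in I$ such that $L\sum_\omega\|u^{\rm heavy}_\omega(s')\|_q^q\lessapprox k^{-\beta}\cE_I$. By Lemma \ref{mass-lem}(1), (2) and \eqref{massI},
$$\|u^{\rm heavy}_\omega(s')\|_{(r)}^2\lesssim\sum_{\tau\subset\omega}\|h_\tau\|_{(r)}^2\lesssim k^dBK^{-d}=BL^{-d}.$$
Also, $u^{\rm heavy}_\omega(s')$ is Fourier supported in a bounded dilate of $\omega$. So the induction hypothesis applies to $u^{\rm heavy}$ on $I$, with initial time $s'$ and parameters
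\begin{equation}\label{heavy}
K'=K/k,\qquad r'=r,\qquad B'\sim B,\qquad\cE'\lessapprox k^{-\beta}\cE_I.
\end{equation}

\medskip
\noindent{\bf Step 4: Closing the induction.}
In both \eqref{light} and \eqref{heavy} we have $1\le K'\le r'$ and $K'r'=|I|\le k^{j-1}$. In both cases the powers of $k$ cancel, and
$$(K')^{-\beta}\cE'\lessapprox K^{-\beta}\cE_I,\qquad(r'/K')^\beta(B')^{1/d}\cE'\lessapprox(r/K)^\beta B^{1/d}\cE_I.$$
We add the decompositions of $u^{\rm light}$ and $u^{\rm heavy}$ on $\R^d\times I$, and sum over $I$ using \eqref{sumI}.
\end{proof}

\subsection{Proof of Theorem \ref{main-thm}}
We regard a family $h=(h_\gamma)_{\gamma\in\cP_N}$ as a function on $\R^d\times\cP_N$, equipped with the product of Lebesgue measure and counting measure. Define
$$\cT h(x,t)=\sum_{\gamma\in\cP_N}U_t\Pi_\gamma h_\gamma(x),$$
where $\varphi=1$ on $[-1,1]^d$. We measure $\cT h$ on $\R^d\times[0,R]$ with $d\nu=R^{-1}dx\,dt$. Since $R\le N^2$, Plancherel's theorem and \eqref{L1} give
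\begin{equation}\label{trivial}
\|\cT\|_{2\to2}\lesssim1,\qquad\|\cT\|_{\infty\to\infty}\lesssim N^d.
\end{equation}

\medskip
\noindent{\bf Step 1: A restricted weak type estimate.}
Let $p=p_\alpha$, so that $N^{d(\frac p2-1)}=R$. We claim that for each $Y\subset\R^d\times\cP_N$ of finite measure and each $\lambda>0$,
\begin{equation}\label{weak}
\lambda^p\,\nu\{|\cT\Id_Y|>\lambda\}\lessapprox R\,|Y|.
\end{equation}
If $\lambda\le N^{d/2}$, this follows from the $L^2$ bound in \eqref{trivial}. If $\lambda>N^d$, then by the $L^\infty$ bound either the set is null or $\lambda\sim N^d$. So we may assume that
$$\lambda^{2/d}=N^{1+\beta}\qquad\text{for some }\beta\in[0,1].$$

Let $K$ be the dyadic number in $[R/N,2R/N)$. Then $K\le N$ and $R\le KN\le2R$. Put $h=\Id_Y$ and $J=[0,KN]$. For $\tau\in\cP_K$, let $u_\tau(t)=\sum_{\gamma\subset\tau}U_t\Pi_\gamma h_\gamma$. We rescale $\tau$ and apply \eqref{alpha1} with $\rho=N/K$ to get
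$$\frac1{|J|}\int_JK\sum_\tau\|u_\tau(t)\|_q^q\,dt\lessapprox N\sum_\gamma\|h_\gamma\|_q^q=N|Y|.$$
Choose $s\in J$ at which the integrand does not exceed its average, and let $g_\tau=u_\tau(s)$. Since $s\le N^2$, Lemma \ref{mass-lem}(2) and \eqref{L1} give
$$\|g_\tau\|_{(N)}^2\lesssim\sum_{\gamma\subset\tau}\|U_s\Pi_\gamma h_\gamma\|_\infty^2\lesssim(N/K)^d.$$
Thus \eqref{hyp} holds with $r=N$, $B\sim N^d$ and $\cE\lessapprox N|Y|$. Proposition \ref{split-prop} and Chebyshev's inequality yield
$$\nu\{|\cT\Id_Y|>\lambda\}\lessapprox k^{d+6}N|Y|\Big(\frac{K^{-\beta}}{\lambda^q}+\frac{(N/K)^\beta N}{\lambda^{q+2/d}}\Big)=2k^{d+6}N|Y|\,\frac{K^{-\beta}}{\lambda^q}.$$
Since $p-q=\frac2d(\frac1\alpha-1)$, we have $\lambda^{p-q}=(R/N)^{1+\beta}\sim K^{1+\beta}$. Therefore
$$\lambda^p\,\nu\{|\cT\Id_Y|>\lambda\}\lessapprox k^{d+6}NK|Y|\sim R^{(d+6)\kappa}R\,|Y|.$$
As $\kappa>0$ is arbitrary, this proves \eqref{weak}.

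\medskip
\noindent{\bf Step 2: Interpolation.}
We apply the Marcinkiewicz theorem for restricted weak type operators \cite[Theorem 1.4.19]{Gr} to \eqref{weak} and the $L^2$ bound. This gives
$$\|\cT\|_{p\to p}\lessapprox N^{d(\frac12-\frac1p)},\qquad2\le p<p_\alpha.$$
For $p\ge p_\alpha$, we use the Riesz--Thorin theorem between an exponent slightly below $p_\alpha$ and the $L^\infty$ bound in \eqref{trivial}. Altogether, for $2\le p<\infty$,
\begin{equation}\label{Tbound}
\|\cT\|_{p\to p}^p\lessapprox N^{d(\frac p2-1)}+R^{-1}N^{d(p-2)}.
\end{equation}

\medskip
\noindent{\bf Step 3: From solutions to neighborhoods.}
Let $F=\sum_\gamma F_\gamma$ be as in the theorem. Let $\chi$ be a Schwartz function on $\R$ with $\widehat\chi=1$ on $[-2,2]$. The Fourier support condition gives
$$F(t)=\frac1R\int_\R\chi(s/R)\,U_sF(t-s)\,ds.$$
By H\"older's inequality and a translation in $t$, for every $m$,
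$$\|F\|_p^p\lesssim_m\sum_{j\in\mathbb Z}(1+|j|)^{-m}\int_\R\frac1R\int_0^R\|U_sU_{jR}F(t)\|_p^p\,ds\,dt.$$
Fix $j$ and $t$, and let $h_\gamma=U_{jR}F_\gamma(t)$. Then $U_sU_{jR}F(t)=\cT h(\cdot,s)$. Since $R\le N^2$, \eqref{L1} gives $\|h_\gamma\|_p\lesssim(1+|j|)^d\|F_\gamma(t)\|_p$. Taking $m>dp+1$, we conclude that
$$\|F\|_p^p\lesssim\|\cT\|_{p\to p}^p\sum_\gamma\|F_\gamma\|_p^p.$$
Now \eqref{main-eq} follows from \eqref{Tbound}. The first term in \eqref{main-eq} dominates when $p\le p_\alpha$, which gives \eqref{conj-eq}.\qed

\subsection{Application to exponential sums}

\begin{proof}[Proof of Corollary \ref{exp-cor}]
Call the exponential sum $S(x,t)$. After adding zero coefficients and covering $I$ by $O(1)$ intervals, we may assume that $N$ is dyadic. A translation in $t$ changes only the arguments of the $a_m$, so we may take $I=[0,N^{-\sigma}]$. Let $R=N^{2-\sigma}$, which corresponds to $\alpha=1/(2-\sigma)$.

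Let $z=(1,\dots,1)$. The centers of the cubes $\gamma\in\cP_N$ are the points $c_\gamma=(m-z/2)/N$ with $m\in\{1,\dots,N\}^d$. Take a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]^n$ and Fourier support in a small ball about the origin. Then
$$F_\gamma(x,t)=a_m\,\psi(x/R,t/R)\,e(x\cdot c_\gamma+t|c_\gamma|^2)$$
is Fourier supported in $\cN_{1/R}(\gamma)$, and $\|F_\gamma\|_p^p\sim R^n|a_m|^p$. On $[0,R]^n$ we have
$$\Big|\sum_\gamma F_\gamma(x,t)\Big|\ge\Big|S\Big(\frac xN-\frac{tz}{N^2},\frac t{N^2}\Big)\Big|.$$
Since $R\ge N$, periodicity in $x$ shows that
$$\Big\|\sum_\gamma F_\gamma\Big\|_p^p\gtrsim\frac{R^n}{|I|}\int_I\int_{[0,1]^d}|S|^p.$$
The corollary now follows from \eqref{main-eq}.
\end{proof}

\end{document}
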